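# Asymptotic Completeness for Pseudorelativistic Nelson Hamiltonians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a pseudorelativistic nucleon that emits and absorbs massive bosons in three space dimensions, in the translation invariant models of Eckmann and Gross. For every smooth radial ultraviolet cutoff we find $g_0>0$ such that, for couplings $|g|<g_0$, the wave operators are unitary on the whole Hilbert space. There is no restriction on the energy, the total momentum or the number of bosons. For Eckmann's renormalised Hamiltonian, which has no cutoff, we prove asymptotic completeness below any prescribed energy if the coupling is small enough. Both results include boson production. They rest on a construction of the wave operators that applies at arbitrary coupling, and that reduces completeness to convexity of the mass shell and a local resolvent bound.

## 1 Introduction

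In [Sch18], Schmidt described the domain and the action of the renormalised Hamiltonians of two models in which a nucleon with relativistic kinetic energy is coupled linearly to a massive scalar field. Once such a Hamiltonian is available, one wants to know whether it has a complete particle interpretation. Does every state decompose, for large times, into a dressed nucleon and freely moving bosons? This property is called asymptotic completeness.

Let $\Theta(p)=\sqrt{p^2+\mu^2}$, with $\mu>0$, be the energy of the nucleon and $\omega(k)=\sqrt{k^2+1}$ that of a boson. The two models differ in the amplitude for a nucleon of momentum $p\in\mathbb R^3$ to emit a boson of momentum $k$.

- Gross [Gro73] used $v_{\rm G}(p,k)=\omega(k)^{-1/2}$. In three dimensions one keeps an ultraviolet cutoff. Deckert and Pizzo [DP14] showed that the mass shell becomes almost flat if it is removed.
- Eckmann [Eck70] used $v_{\rm E}(p,k)=(\Theta(p)\Theta(p-k)\omega(k))^{-1/2}$. Here the cutoff can be removed. Scattering theory for this model goes back to [Eck70, Alb73].

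For a confined particle, asymptotic completeness is known at all energies [DG99], also without cutoff [Amm00]. The translation invariant problem is harder. Bosons may travel along with the nucleon, and the recoiling nucleon may catch up with bosons that have already left. Since the dispersion relations are not quadratic, the usual convexity arguments of $N$-body theory do not apply.

Fröhlich, Griesemer and Schlein [FGS04] treated a slow, weakly coupled electron and massless bosons with an infrared cutoff. Gérard, Møller and Rasmussen [GMR11] treated models truncated to at most one boson. A particle in a Fermi gas was considered in [DM89]. For the massive Nelson model, the best result known to us is that of Dybalski and Møller [DyM15], based on [MR13]. It holds at arbitrary coupling and with an ultraviolet cutoff, but only below the two-boson threshold, where no bosons can be produced. The region above this threshold is left open there.

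We pass all thresholds at weak coupling. Our main theorem gives a range of couplings, *independent of the energy*, in which the cutoff models are asymptotically complete. This independence is the main difficulty. At energy $E$ there can be about $E$ bosons, and the perturbative method of Iorio and O'Carroll [IO72] requires the coupling to tend to zero as the number of particles grows. That method therefore gives no nonzero coupling at which the whole theory is complete. A second theorem removes the cutoff in Eckmann's model, for energies below an arbitrary bound.

The proof has two parts. In Section 3 we construct a unitary dressing transformation, after which the interaction is localised near the nucleon and vanishes when no boson is present. An induction in the energy, which removes one distant boson at a time, reduces completeness to a bound on single matrix elements of the resolvent. This part needs neither a cutoff nor small coupling.

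In Section 4 we prove that bound at all energies, thresholds included. We eliminate the virtual states and use a conjugate operator built from the vector field $k-u\omega(k)$, where $u$ is the velocity of the centre of mass. Its commutator with the Hamiltonian is essentially the kinetic energy relative to that centre. This kinetic energy dominates the remaining interaction uniformly in the number of bosons.

Several tools are borrowed. Dressing transformations go back to Faddeev [Fad63], and we build ours by averaging in time, as in Haag–Ruelle theory and in [HW05]. The induction over subsystems follows the pattern of Faddeev's three-body theory, and the dispersive estimate is a version of one in [IO72]. We use the smooth Feshbach map [BCFS03, GH08], and Mourre's differential inequality [Mou81] with a weakly positive commutator, as in [BKM96, Ric06]. The resolvent expansion in the Appendix is that of Hepp and Eckmann [Eck70], in the form suggested by [Sch18].

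## 2 Assumptions and Theorems

Let $\mathcal F$ be the bosonic Fock space over $\mathfrak h=L^2(\mathbb R^3)$, with vacuum $\varnothing$, number operator $N$ and field energy $H_f=\mathrm d\Gamma(\omega)$. Put $\mathcal F_+=\varnothing^\perp$. Let $\mathcal D$ be the space of vectors with finitely many components, all in $C_c^\infty$.

The Hamiltonian $H$ on $L^2(\mathbb R^3)\otimes\mathcal F$ commutes with the total momentum, so it is a direct integral of operators $H(P)$ on $\mathcal F$. On the fibre $P$ the nucleon has momentum $p=P-\mathrm d\Gamma(k)$. With $L(P)=\Theta(p)+H_f$ and $g\in\mathbb R$,
$$
H(P)=L(P)+g\big(a(v)+a^*(v)\big),\qquad a^*(v)=\int a^*(k)\,v(p,k)\,\mathrm dk .
$$

**Condition 2.1.** One of the following holds.

a) *(Cutoff models.)* We have $v=\eta(k)v_{\rm G}$ or $v=\eta(k)v_{\rm E}$, where $\eta\in C_c^\infty(\mathbb R^3)$ is real and radial.

b) *(Eckmann's renormalised model.)* $H$ is the norm resolvent limit, as $\Lambda\to\infty$, of the Hamiltonians with $v=1(|k|\le\Lambda)v_{\rm E}$ and with the counter term
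$$
E_\Lambda(p)=g^2\int\frac{v(p,k)^2}{\Theta(p-k)+\omega(k)}\,\mathrm dk
$$
added. This is the operator $H^{\nu=2}$ of [Sch18].

Let $S(P)=\inf\sigma(H(P))$ and $H_0(P)=S(p)+H_f$. The operator $H_0$ describes a dressed nucleon together with free bosons. Where $S(P)$ is a simple eigenvalue, let $\Psi(P)$ be the normalised eigenvector with $z(P):=\langle\varnothing,\Psi(P)\rangle\ge0$. For an $n$-boson wave function $\varphi$ put
$$
I\varphi=\frac1{\sqrt{n!}}\int\varphi(k_1,\dots,k_n)\,a^*(k_1)\cdots a^*(k_n)\,\Psi\Big(P-\sum_j k_j\Big)\,\mathrm dk_1\cdots\mathrm dk_n .
$$
We say that $H$ is *asymptotically complete below $E$* if, for every $P$, the wave operators
$$
\Omega_\pm(P)=\operatorname*{s-lim}_{t\to\pm\infty}\mathrm e^{\mathrm itH(P)}\,I\,\mathrm e^{-\mathrm itH_0(P)}
$$
exist on $\operatorname{Ran}1(H_0(P)<E)$ and map this space unitarily onto $\operatorname{Ran}1(H(P)<E)$.

**Theorem 2.2.** *Assume Condition 2.1 a). There is $g_0>0$, depending only on $\mu$ and $\eta$, such that the following holds for $|g|<g_0$ and every $P\in\mathbb R^3$.*

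*The number $S(P)$ is an isolated simple eigenvalue of $H(P)$, and $H$ is asymptotically complete below every energy. Thus $\Omega_\pm(P)$ extend to unitary operators on $\mathcal F$ with*
$$
H(P)=\Omega_\pm(P)\,H_0(P)\,\Omega_\pm(P)^* ,
$$
*and the scattering operator $\Omega_+^*\Omega_-$ is unitary. Apart from $S(P)$, the spectrum of $H(P)$ is purely absolutely continuous.*

**Theorem 2.3.** *Assume Condition 2.1 b). For every $E\in\mathbb R$ there is $g_E>0$ such that $H$ is asymptotically complete below $E$ for $|g|<g_E$.*

The construction behind both theorems yields the following criterion, which holds at any coupling.

**Condition 2.4.** Let $E\in\mathbb R$.

a) Whenever $S(P)<E+3$, the number $S(P)$ is an isolated simple eigenvalue of $H(P)$, we have $z(P)>0$, and the Hessian $S''(P)$ is positive definite.

b) Whenever $S(P)<e\le E$ and $\varphi\in\mathcal D$,
$$
\sup_{0<\lambda\le1}\big|\langle\varphi,(H(P)-e-\mathrm i\lambda)^{-1}\varphi\rangle\big|<\infty .
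$$

Part b) expresses the absence of excited bound states and of threshold resonances. No uniformity in $P$, $e$ or $\varphi$ is required.

**Proposition 2.5.** *Let $g$ be arbitrary and assume Conditions 2.1 and 2.4. Then $H$ is asymptotically complete below $E$. The spectrum of $H(P)$ in $(S(P),E)$ is purely absolutely continuous.*

Proposition 2.5 and Theorem 2.3 are proved in Section 3. In Section 4 we prove Theorem 2.2 by verifying Condition 2.4 for all $E$ at once.

## 3 Construction of the Wave Operators

Throughout this section $E$ is fixed and Conditions 2.1 and 2.4 a) hold. Constants may depend on $E$.

### 3.1 Local families of operators

We consider families $X(q)$ of bounded operators on $\mathcal F$, where $q=(P,e)\in\mathbb R^3\times(-\infty,E]$. The parameter $e$ is the available energy. Removing a boson changes $q$, so we set
$$
X_k(q)=X(P-k,\,e-\omega(k)),\qquad \hat X=\int^\oplus X_k\,\mathrm dk\quad\text{on }\ \mathfrak h\otimes\mathcal F=L^2(\mathbb R^3;\mathcal F).
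$$
Let $a:D(N^{1/2})\to\mathfrak h\otimes\mathcal F$ be given by $(a\psi)(k)=a(k)\psi$.

We write $X\in\mathcal M$ if both $X$ and $X^*$ have the following properties. The family is smooth in $q$, and it is uniformly bounded together with each derivative. It preserves $D(N^{1/2})$, and
$$
aX=\hat Xa+\delta X,\qquad(\delta X\psi)(k)=\delta_kX\,\psi,\qquad\sup_{q,k}\ \omega(k)^{7/4}\|\partial_k^\alpha\delta_kX\|<\infty\ \text{ for all }\alpha .
$$
Smoothness of $\delta_kX$ in $k$ means that $X$ affects only bosons near the nucleon. We write $X\in\mathcal M_0$ if, in addition, $(N+1)^lX(N+1)^l$ is uniformly bounded for every $l$.

The rule $\delta_k(XY)=(\delta_kX)Y+X_k\delta_kY$ shows that both classes are $*$-algebras. Both are invariant under conjugation by $\mathrm e^{\mathrm i\vartheta N}$. If $X\in\mathcal M$ is self-adjoint, Duhamel's formula shows that the bounds for $\mathrm e^{\mathrm itX}$ grow polynomially in $t$. Hence $\phi(X)\in\mathcal M$ for smooth $\phi$. If $X\in\mathcal M_0$, then $\phi(X)-\phi(0)=\phi'(0)X+X\tilde\phi(X)X\in\mathcal M_0$, with a smooth $\tilde\phi$.

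The ultraviolet problem enters only through the next lemma, which is proved in the Appendix.

**Lemma 3.1.** *For large $\lambda$, the family $R(q)=(H(P)-e+\lambda)^{-1}$ is positive and belongs to $\mathcal M$. The families $N^{3j/8}R^j$, $j\in\mathbb N$, are uniformly bounded, and $\|R(q)\|\le C(\Theta(P)-e+\lambda)^{-3/4}$. These bounds are uniform for bounded $g$. As $g\to0$, the family $R$ and its $q$-derivatives converge uniformly to those for $g=0$.*

It follows that $S$ is continuous and tends to infinity. By perturbation theory, $S$ and $z$ are smooth on $\{S<E+3\}$.

If $\phi$ is smooth and vanishes on $[2,\infty)$, then $\phi(H-e)\in\mathcal M_0$, because it is a smooth function of $R$ vanishing near zero. The multiplication operators $\phi(H_0-e)z(p)^j$, $j\in\mathbb Z$, also belong to $\mathcal M_0$, with $\delta_k=0$.

Let $x=\mathrm i\nabla_k$ be the position of a boson relative to the nucleon, and define
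$$
h=x^2+\omega(k)^{1/100},\qquad\rho=h^{-4},\qquad B_0=\mathrm d\Gamma(\rho)^{1/2},\qquad B=N^{-1}B_0,
$$
with $B\varnothing=0$. The operator $h\geq1$ has compact resolvent, and $B^2\le N^{-1}$ on $\mathcal F_+$. Since $h^{16}$ is a differential operator in $k$ with coefficients $O(\omega^{0.16})$,
$$
\sup_q\|h^{16}\,\delta X\|<\infty\qquad\text{for }X\in\mathcal M. \tag{3.1}
$$
We write $\Pi_n=1(N\le n)$.

**Lemma 3.2.** *Let $W\in\mathcal M_0$ be self-adjoint with $W(q)\varnothing=0$ for all $q$.*

1. *We have $W=B\mathcal WB$, where $\mathcal W(q)$ is bounded on $\mathcal F_+$ and norm continuous in $q$. If $\sup_q\|W\|\to0$ while the bounds defining $\mathcal M_0$ remain uniform, then $\sup_q\|\mathcal W\|\to0$.*
2. *For every $n$, we have $\|h^2\,\delta W\,\Pi_n\psi\|\le C_n\|B\psi\|$.*

*Proof.* Let $X=W^2$. On $\mathcal F\otimes\mathcal F$, let $X^{(1)}$ act on the first factor, with $q$ reduced by the momentum and energy of the second factor. For a vector $\psi$ with finitely many bosons put
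$$
\psi_\vartheta=\exp\Big(\vartheta\int\big(a_2^*(k)a_1(k)-a_1^*(k)a_2(k)\big)\mathrm dk\Big)(\psi\otimes\varnothing).
$$
The function $\langle\psi_\vartheta,X^{(1)}\psi_\vartheta\rangle$ equals $\|W\psi\|^2$ at $\vartheta=0$. It vanishes at $\vartheta=\pi/2$, where $\psi_\vartheta=\varnothing\otimes\psi$. Since $a_2(k)X^{(1)}=X_k^{(1)}a_2(k)$, its derivative is
$$
-2\operatorname{Re}\int\big\langle a_2(k)\psi_\vartheta,(\delta_kX)^{(1)}\psi_\vartheta\big\rangle\,\mathrm dk .
$$
Now $a_2(k)\psi_\vartheta=\sin\vartheta\,(a(k)\psi)_\vartheta$. Hence (3.1) gives
$$
\|W\psi\|^2\le C\|\mathrm d\Gamma(h^{-32})^{1/2}\psi\|\,\|\psi\|\le C\|B_0^8\psi\|\,\|\psi\| .
$$
Thus $\|W1(B_0\le s)\|\le Cs^4$. Interpolating with the decay in $N$, we obtain for every $l$
$$
\|N^lWN^l\,1(B_0\le s)\|\le C_l\,s^3. \tag{3.2}
$$

Decompose $\mathcal F_+$ into the blocks $B_0>1/2$ and $s/2<B_0\le s$, with dyadic $s\le1/2$. By (3.2) and its adjoint, the $(s,s')$ block of $N^lB_0^{-1}WB_0^{-1}N^l$ has norm at most $C\min(s,s')^3/(ss')$. This is summable. So $\mathcal W$ is bounded, and it is a uniform limit of its compressions to $\{B_0>s,\ N\le n\}$. This proves the first claim.

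For $\psi\in\operatorname{Ran}\Pi_n1(B_0\le s)$, the bound (3.2) gives
$$
\|\delta W\psi\|\le\|aW\psi\|+\|\hat Wa\psi\|\le C_ns^3\|\psi\|.
$$
Interpolation with (3.1) yields $\|h^2\delta W\psi\|\le C_ns^{21/8}\|\psi\|$. Summing over dyadic $s$ proves the second claim. ∎

### 3.2 The dressing transformation

**Proposition 3.3.** *There is a unitary family $U\in1+\mathcal M_0$ such that $U(q)\varnothing=\Psi(P)$ whenever $S(P)\le e+1$.*

*Proof.* Suppose that $X\in\mathcal M_0$ satisfies $X=X\Pi_n$ for some $n$. Let $X_+$ be the part of $X$ that raises the boson number. It is obtained from $X$ by subtracting finitely many Fourier coefficients of $\mathrm e^{\mathrm i\vartheta N}X\mathrm e^{-\mathrm i\vartheta N}$. So $X_+$ belongs to $\mathcal M_0$. It is nilpotent, and
$$
X_+^*\varnothing=0,\qquad X_+\varnothing=X\varnothing-\langle\varnothing,X\varnothing\rangle\varnothing .
$$

Choose a smooth $\phi$ that equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. The spectral gap of $H(P)$ is bounded below on the compact set $\{S\le E+2\}$. Choose a Schwartz function $\gamma$ of integral one whose Fourier transform is supported within this gap. Then
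$$
Y=\int\gamma(t)\,\mathrm e^{-\mathrm it(H-e)}\phi(H-e)\,\phi(H_0-e)\,\mathrm e^{\mathrm it(H_0-e)}\,\mathrm dt
$$
belongs to $\mathcal M_0$. If $S(P)\le e+1$, then $Y\varnothing=z\Psi$. Put
$$
J_1=1+\big(Yz(p)^{-2}\big)_+,\qquad J_2=1+\big(J_1^*J_1\,\phi(H_0-e)z(p)^2\big)_+,\qquad J=J_1(J_2^*)^{-1}.
$$
By nilpotency, all three families are invertible in $1+\mathcal M_0$.

Let $S(P)\le e+1$. Then $J_1\varnothing=\Psi/z$, $J_2^*\varnothing=\varnothing$ and $J_2\varnothing=z^2J_1^*J_1\varnothing$. Hence $J\varnothing=\Psi/z$ and $J^*J\varnothing=z^{-2}\varnothing$. So $U=J(J^*J)^{-1/2}$ has the required properties. ∎

Fix a smooth non-increasing function $f$ with $f(y)=1-y$ for $|y|\le1/2$ and $f(y)=0$ for $y\ge1$. Define
$$
F_0=f(H_0-e),\qquad F=U^*f(H-e)U,\qquad W=F-F_0 .
$$
Then $W\in\mathcal M_0$, and $W\varnothing=0$ for every $q$. Indeed, for $S(P)\le e+1$ this follows from Proposition 3.3, and otherwise $F=0$ and $F_0\varnothing=0$. So $W=B\mathcal WB$ by Lemma 3.2. The spectral value $1$ of $F$ corresponds to the energy $e$.

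### 3.3 The free resolvent

For $|\zeta-1|\le1/4$ and $\operatorname{Im}\zeta\ne0$, put $G_0=(F_0-\zeta)^{-1}$ and $K_0=BG_0B$. On $\mathfrak h\otimes\mathcal F$ let
$$
b_1=\rho^{1/2}\otimes1,\qquad b_2=1\otimes B .
$$
Call a bounded operator $X$ with values in $\mathfrak h\otimes\mathcal F$ *tight* if $\|1(h>r)X\|\to0$ as $r\to\infty$.

Every operator $b_1X$ is tight, and so are norm limits of tight operators. Tightness is preserved under left multiplication by a bounded, norm continuous function $\Phi(k)$ with values in the operators on $\mathcal F$. To see this, it suffices to consider $\Phi(k)\xi(k)$ for an eigenfunction $\xi$ of $h$, and to approximate it in $L^2$ by simple functions.

**Lemma 3.4.** *The operators $K_0$ and $b_i\hat G_0b_j$ extend to norm continuous functions of $(q,\zeta)$ for $\operatorname{Im}\zeta\ge0$, and likewise for $\operatorname{Im}\zeta\le0$. The operator $b_i\hat G_0b_j$ is tight unless $i=j=2$.*

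*Proof.* Choose a cutoff $\Xi=\Pi_n\,\phi_1(p)\prod_j\phi_2(k_j)$ that equals one where $H_0\le E+1$. Here $\phi_1,\phi_2\in C_c^\infty$ and $\operatorname{supp}\phi_1\subset\{S<E+3\}$. For $\operatorname{Im}\zeta>0$,
$$
G_0=\mathrm i\int_0^\infty\mathrm e^{\mathrm it(H_0-e+\zeta-1)}\,\Xi\,\mathrm dt+G_{\rm reg},
$$
where $G_{\rm reg}$ is bounded and norm continuous up to the real axis. We show that, on each of the finitely many sectors involved and for any two bosons $i,j$,
$$
\big\|\langle x_i\rangle^{-2}\,\mathrm e^{\mathrm itH_0}\Xi\,\langle x_j\rangle^{-2}\big\|\le C\langle t\rangle^{-3/2}. \tag{3.3}
$$

We use the stationary phase bound
$$
\sup_x\Big|\int\mathrm e^{\mathrm ikx+\mathrm it\Phi(k)}\phi(k)\,\mathrm dk\Big|\le C\langle t\rangle^{-3/2}.
$$
It holds, locally uniformly in parameters, if $\phi\in C_c^\infty$ and $\Phi''$ is nondegenerate on $\operatorname{supp}\phi$.

Fix the momenta of all other bosons, and let $P'$ be the momentum that remains. If $i=j$, apply the bound to the strictly convex phase $S(P'-k)+\omega(k)$, and use $\langle x\rangle^{-2}\in L^2(\mathbb R^3)$.

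If $i\ne j$, the factors depending only on $k_j$ commute with $\langle x_i\rangle^{-2}$, and vice versa, so they can be dropped. What remains is a function of $k_i+k_j$ with phase $tS(P'-k_i-k_j)$. At fixed $x_i-x_j$ it is a convolution in $x_i$ whose kernel is $O(\langle t\rangle^{-3/2})$. The two weights make this a Hilbert–Schmidt operator with norm $O(\langle t\rangle^{-3/2})$. This proves (3.3).

The operator $\langle x\rangle^2\rho^{1/2}$ is bounded. On the $n$-fold tensor product, $B_0=\sum_j\rho_j^{1/2}C_j$ with contractions $C_j$. So all the weighted time integrals converge in norm, which gives continuity. If $i=1$ or $j=1$, the integrands and the contribution of $G_{\rm reg}$ are tight by the remarks preceding the lemma. ∎

We write $K_0(q,1)$ for the boundary value from the upper half plane.

### 3.4 Induction in the energy

**Proposition 3.5.** *Assume also Condition 2.4 b). Then $1+K_0(q,1)\mathcal W(q)$ is invertible on $\mathcal F_+$ for every $q$.*

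*Proof.* For non-real $\zeta$ put $G=(F-\zeta)^{-1}$ and $K=BGB$. The resolvent identity gives
$$
(1+K_0\mathcal W)^{-1}=1-K\mathcal W,\qquad G=G_0-G_0B\mathcal TBG_0,\qquad\mathcal T:=\mathcal W(1+K_0\mathcal W)^{-1}. \tag{3.4}
$$
It therefore suffices to bound $K$ at $\zeta=1+\mathrm i\lambda$, uniformly for $0<|\lambda|\le1/4$.

If $e\le\inf S-1$, then $W=0$. Since $\omega\ge1$, we may assume by induction that the proposition holds at all points $(P-k,e-\omega(k))$. If $e\le S(P)$, then $1$ is not in the spectrum of $F$ on $\mathcal F_+$, and we are done. So let $e>S(P)$.

*Step 1: one boson removed.* By the induction hypothesis, $\mathcal T_k$ is norm continuous in $(k,\lambda)$ up to $\lambda=\pm0$. It vanishes for large $k$. By (3.4),
$$
b_i\hat Gb_j=b_i\hat G_0b_j-(b_i\hat G_0b_2)\,\hat{\mathcal T}\,(b_2\hat G_0b_j).
$$
These operators are thus norm continuous up to $\lambda=\pm0$.

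For $j=1$ they are tight. This follows from Lemma 3.4, because $\hat{\mathcal T}$ and $b_2\hat G_0b_2$ are bounded continuous functions of $k$. By compactness, the tightness is uniform in $\lambda$.

*Step 2: reduction to finite rank.* Choose $n$ so large that $F_0=0$ on $\{N>n\}$ and
$$
\|K_0(1-\Pi_n)\|\,(1+\|\mathcal W\|)\le\tfrac14 .
$$
This is possible because $B^2\le N^{-1}$.

Let $\xi\in\Pi_n\mathcal F_+$, $\psi=GB\xi$ and $\varphi=B\psi=K\xi$. From $\psi=G_0B(\xi-\mathcal W\varphi)$ we get
$$
\|(1-\Pi_n)\varphi\|\le\tfrac14\|\varphi\|,\qquad\|(1-\Pi_n)\psi\|\le C\|\varphi\| .
$$
By Lemma 3.2 and (3.1), it follows that $\delta W\psi=b_1\Phi$ with $\|\Phi\|\le C\|\varphi\|$. Moreover $\psi\in D(N^{1/2})$. Applying $a$ to $(F-\zeta)\psi=B\xi$ gives
$$
a\psi=\hat G\,(aB\xi-b_1\Phi).
$$

We have
$$
aB=(1\otimes(N+1))^{-1}(\rho\otimes1+1\otimes B_0^2)^{1/2}\,a .
$$
The operator in front of $a$ commutes with $b_1$ and $b_2$, and is bounded above by $b_1+b_2$. Hence $aB\xi=b_1\Phi_1+b_2\Phi_2$ with $\|\Phi_i\|\le C\|\xi\|$. By Step 1, for large $r$,
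$$
\|1(h>r)\,a\varphi\|\le\sum_{i=1,2}\|1(h>r)\,b_i\,a\psi\|\le C\|\xi\|+\tfrac14\|\varphi\| .
$$

Let $\Gamma$ be the finite rank projection onto the states in $\mathcal F_+$ with at most $n$ bosons, all of them in $\{h\le r\}$. Then
$$
\|(1-\Gamma)\varphi\|\le\|(1-\Pi_n)\varphi\|+\|1(h>r)a\varphi\| ,
$$
and therefore
$$
\|K\xi\|\le C\|\xi\|+2\|\Gamma K\xi\|\qquad\text{for }\xi\in\Pi_n\mathcal F_+. \tag{3.5}
$$
Also $K(1-\Pi_n)=(1-K\mathcal W)K_0(1-\Pi_n)$ has norm at most $\frac14(1+\|K\|)$. So $\|K\|\le C(1+\|\Gamma K\|)$. Applying (3.5) to $K^*$, which is $K$ at $\bar\zeta$, we conclude that
$$
\|K\|\le C(1+\|\Gamma K\Gamma\|). \tag{3.6}
$$

*Step 3: the finite rank part.* By (3.6), it is enough to bound $\langle\xi,K\xi'\rangle$ for $\xi,\xi'$ in a dense subspace of $\mathcal F_+$. Indeed, approximating a basis of $\operatorname{Ran}\Gamma$ then gives $\|\Gamma K\Gamma\|\le C_\varepsilon+\varepsilon\|K\|$.

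Let $\mathcal X$ be the form domain of $\mathrm d\Gamma(\rho^{-1})$. By the Cauchy–Schwarz inequality, $B^{-2}\le\mathrm d\Gamma(\rho^{-1})$ on $\mathcal F_+$. The identity $aU=\hat Ua+\delta U$, the smoothness of $U_k$ and (3.1) show that $U$ is bounded on $\mathcal X$. The same holds for $U^*$.

As $\mathcal D$ is dense in $\mathcal X$, the vectors $\xi=B^{-1}1(N\ge1)U^*\varphi$ with $\varphi\in\mathcal D$ are dense in $\mathcal F_+$. For these,
$$
\langle\xi,K\xi\rangle=\langle\varphi,(f(H-e)-\zeta)^{-1}\varphi\rangle-\frac{|\langle\Psi,\varphi\rangle|^2}{f(S(P)-e)-\zeta}.
$$
The last term is bounded because $e>S(P)$. The operator $(f(H-e)-\zeta)^{-1}+(H-e+\mathrm i\lambda)^{-1}$ is uniformly bounded. Condition 2.4 b) and polarisation finish the proof. ∎

### 3.5 Proof of Proposition 2.5

We use the Kato–Lavine theorem [RS78, Theorems XIII.30 and XIII.31] in the following form. Let $F-F_0=B\mathcal WB$, with all operators bounded and self-adjoint. Suppose that $B(F_0-\zeta)^{-1}B$ and $B(F-\zeta)^{-1}B$ are bounded for non-real $\zeta$ near an open interval $\mathcal J$. Then the limits of $\mathrm e^{\mathrm itF}\mathrm e^{-\mathrm itF_0}$ as $t\to\pm\infty$ exist on $\operatorname{Ran}1_{\mathcal J}(F_0)$, and they map this space unitarily onto $\operatorname{Ran}1_{\mathcal J}(F)$.

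Fix $q=(P,e)$. By Proposition 3.5, Lemma 3.4 and (3.4), the theorem applies on $\mathcal F_+$ for a small interval $\mathcal J$ around $1$. On the corresponding spectral subspaces $f$ is affine. So there is an open interval $\mathcal J'\ni e$ such that the limits
$$
\lim_{t\to\pm\infty}\mathrm e^{\mathrm itH}\,U(q)\,\mathrm e^{-\mathrm itH_0}
$$
map $\operatorname{Ran}1_{\mathcal J'}(H_0)$ unitarily onto $\operatorname{Ran}1_{\mathcal J'}(H)$. The vacuum is included, since $U\varnothing=\Psi$ if $S(P)\in\mathcal J'$.

It remains to replace $U$ by $I$. Let $\varphi$ be an $n$-boson function, $n\geq1$, supported in $\{H_0\le e+1\}$. Since $\varphi=n^{-1}a^*a\varphi$,
$$
U\varphi=n^{-1}a^*\hat Ua\varphi+n^{-1}(\delta U^*)^*a\varphi .
$$
By (3.1), the last term has norm at most $C\|B_0\varphi\|$. All its moments of $N$ are bounded, because this is true of the other two terms.

Repeat this step until all $n$ bosons have been removed. Then $U$ acts on the vacuum and produces $\Psi(P-\sum k_j)$, so the leading term is $I\varphi$. Each error term consists of fewer than $n$ factors $a^*$, applied to a vector of norm $O(\|B_0\varphi\|)$ with bounded moments of $N$. By interpolation, $\|(U-I)\varphi\|\to0$ if $\varphi$ stays bounded and $\|B_0\varphi\|\to0$.

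By (3.3) and density, $\|B_0\mathrm e^{-\mathrm itH_0}\varphi\|\to0$. So the limits above are $\Omega_\pm(P)$. Covering $[\inf S,E]$ by finitely many intervals $\mathcal J'$ proves completeness.

Finally, Lemma 3.4 and the density of $\operatorname{Ran}B$ show that $H_0$ is absolutely continuous on $\mathcal F_+$ below $E$. This gives the statement on the spectrum. ∎

### 3.6 Proof of Theorem 2.3

The operator $L(P)$ has the isolated simple ground state $\varnothing$, with energy $\Theta(P)$ and a gap that is locally uniform in $P$. By Lemma 3.1, the set $\{S<E+3\}$ stays in a fixed ball for small $g$. On that ball $S\to\Theta$ and $z\to1$, with all derivatives, as $g\to0$. So Condition 2.4 a) holds for small $g$, and all bounds in Sections 3.1–3.3 are uniform in $g$.

As $g\to0$, the operator $Y$ in Proposition 3.3 tends to $\phi(L-e)^2$, which conserves the boson number. Hence $J_1$, $J_2$ and $U$ tend to $1$, and $W\to0$, uniformly in $q$. Lemma 3.2 gives $\mathcal W\to0$, while $K_0$ remains bounded.

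For small $g$, the conclusion of Proposition 3.5 thus follows from the Neumann series. This was the only use of Condition 2.4 b), so Section 3.5 applies. ∎

## 4 Proof of Theorem 2.2

We now assume Condition 2.1 a). Let $\operatorname{supp}\eta\subset\{|k|\le\kappa\}$, and put
$$
\epsilon_0=\min_{|k|\le\kappa}(\omega(k)-|k|)>0.
$$
Constants denoted by $C$ depend only on $\mu$ and $\eta$. Constants denoted by $C'$ may also depend on $P$, $e$ and $\varphi$. Only the former restrict the size of $g$.

### 4.1 The mass shell

We compactify momentum space. Put $w=p/\Theta(p)$ and $y=1/\Theta(p)$. Then $\nu(p)=(w,\mu y)$ lies in the closed upper half $\mathbb S_+$ of the unit sphere in $\mathbb R^4$.

**Lemma 4.1.** *For small $g$, Condition 2.4 a) holds for every $E$. We have $S=\Theta+\sigma(\nu)$, where $\sigma$ is smooth on $\mathbb S_+$ and $\|\sigma\|_{C^3}\le Cg^2$. Moreover $|\nabla S|<1$ and $|S''|\le C/\Theta$.*

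*Given $p_0$, let $w_0=p_0/\Theta(p_0)$, $u=\nabla S(p_0)$ and*
$$
\pi(p)=p-p_0-u\,\big(S(p)-S(p_0)\big).
$$
*Then, uniformly in $p$ and $p_0$,*
$$
\big|\nabla S(p)-u-(w-w_0)\big|+\big|y\,\pi(p)-(w-w_0)\big|\le Cg^2|w-w_0|. \tag{4.1}
$$

*Proof.* First consider only bosons with $|k|\le\kappa$. With $\nu=\nu(P)$ and $d=|\nu-y(K,0)|$, we have
$$
\frac{\Theta(P-K)}{\Theta(P)}=d\ge\frac{\mu}{\mu+|K|},\qquad\Theta(P-K)-\Theta(P)=\frac{yK^2-2w\cdot K}{1+d}.
$$
So the functions $L(P)-\Theta(P)$ and $v(P-K,k)$ extend smoothly to $\nu\in\mathbb S_+$. Their derivatives are polynomially bounded in the boson number. Also $L(P)-\Theta(P)\ge\epsilon_0N$.

Let $\Phi=a(v)+a^*(v)$. For $|\varsigma|\le\epsilon_0/2$, let $r=(L(P)-\Theta(P)-\varsigma)^{-1}$ on $\mathcal F_+$, and $r\varnothing=0$. The series
$$
\Sigma(\nu,\varsigma)=\sum_{l\ge1}(-1)^lg^{l+1}\langle\varnothing,\Phi(r\Phi)^l\varnothing\rangle
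$$
converges geometrically for small $g$, since $\Phi$ is bounded by $C(N+1)^{1/2}$. Differentiation costs only powers of $l$. So $\Sigma$ is smooth and of order $g^2$ in each $C^j$ norm.

The equation $\varsigma=\Sigma(\nu,\varsigma)$ therefore has a unique solution $\sigma(\nu)$, which is smooth and of order $g^2$ in $C^3$. By the Schur complement formula, $\Theta(P)+\sigma$ is an eigenvalue whose eigenvector overlaps $\varnothing$. It is the isolated simple ground state energy, because the compression of $H(P)-\Theta(P)$ to $\mathcal F_+$ is at least $\epsilon_0/2$.

By rotation invariance, $\sigma$ has a constant value $\sigma_0$ at $y=0$. Write $\sigma=\sigma_0+y\sigma_1$. Since $\nabla_py=-y^2w$ and $\nabla_pw=y(1-w\otimes w)$,
$$
\nabla S=w+y^2\sigma_2,\qquad y(S-\sigma_0)=1+y^2\sigma_1,
$$
where $\sigma_1$ and $\sigma_2$ are of order $g^2$ in $C^1(\mathbb S_+)$. As $\mu^2y^2=1-|w|^2$, the functions $y^2\sigma_i$ are Lipschitz in $w$ with constant $Cg^2$.

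This gives $|\nabla S|<1$ and the first half of (4.1). It also gives $S''=(1+O(g^2))\Theta''$ as a product of matrices. Hence $S''$ is nondegenerate and bounded by $C/\Theta$. It is positive at the origin, and so positive everywhere.

The vector $c=p_0-u(S(p_0)-\sigma_0)$ satisfies $|c|\le Cg^2y_0$, where $y_0=1/\Theta(p_0)$. The function
$$
y\pi=w-u(1+y^2\sigma_1)-cy
$$
vanishes at $p_0$. Since $y_0|y-y_0|\le|y^2-y_0^2|\le C|w-w_0|$, the second half of (4.1) follows.

Bosons with $|k|>\kappa$ are uncoupled. In their presence the energy is at least $S(P-\sum k_j)+\sum\omega(k_j)$. This expression is larger than $S(P)$, because $|\nabla S|<1$. It tends to infinity with the number and the momenta of these bosons. So $S(P)$ remains an isolated simple ground state energy on all of $\mathcal F$. ∎

### 4.2 The conjugate operator

Fix $P$ and $e>S(P)$. There is $p_0$ on the segment from $0$ to $P$ such that, with $u=\nabla S(p_0)$,
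$$
p_0+u\,(e-S(p_0))=P. \tag{4.2}
$$
This follows from the intermediate value theorem, since $S$ is radial and convex. Define
$$
\beta(k)=k-u\omega(k),\qquad\theta(k)=\omega(k)\,|\nabla\omega(k)-u|^2,\qquad\tau(p)=\pi(p)\cdot(\nabla S(p)-u),
$$
and the multiplication operators
$$
T=\mathrm d\Gamma(\theta)+\tau(p),\qquad D=H_0-e,\qquad Z=(T+D^2)^{1/2}.
$$
By (4.1),
$$
\tau\ge\tfrac12\Theta|w-w_0|^2,\qquad|\pi|\le C\Theta|w-w_0|,\qquad|\nabla S-u|+|\nabla\tau|\le C|w-w_0|. \tag{4.3}
$$
Thus $T\geq0$. It measures the kinetic energy relative to the velocity $u$.

Let $A=\mathrm d\Gamma\big(\tfrac12(\beta\cdot x+x\cdot\beta)\big)$. This operator generates the flow of the Lipschitz vector field $\beta$, and $\mathrm e^{\mathrm itA}$ preserves $\mathcal D$ and $D(H_0)$. Write $\dot X=\mathrm i[X,A]$. On multiplication operators this is the derivative $\sum_j\beta(k_j)\cdot\nabla_{k_j}$.

By (4.2) and the identity $\beta=\omega(\nabla\omega-u)$,
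$$
\dot p=-\mathrm d\Gamma(\beta)=\pi(p)+uD,\qquad\dot D=T+D\,u\cdot(\nabla S(p)-u). \tag{4.4}
$$
These formulas do not involve the number of bosons. Using $|\beta\cdot\nabla\theta|\le C\theta$ and (4.3), we obtain
$$
|\dot p|\le C\Theta\min(Z,\,1+|D|),\qquad|\dot D|+|\ddot D|+|\dot T|\le CZ^2,\qquad\dot D\ge\tfrac12T-CD^2. \tag{4.5}
$$
Since $T\le C'(1+|D|)$, we also have $|\dot D|\le C'Z$.

Adding a boson with $|k|\le\kappa$ raises $D$ by at least $\epsilon_0$, and changes $D$ and $T$ by at most $C$. The change of variables $k\mapsto\nabla\omega(k)$ gives, uniformly in $u$,
$$
\int_{|k|\le\kappa,\ \theta\le s^2}\frac{\mathrm dk}{\theta(k)}\le Cs. \tag{4.6}
$$

A *vertex* is an operator $\int\phi(k)a(k)\,\mathrm dk$ or its adjoint, where $\phi(k)$ is a multiplication operator that vanishes for $|k|>\kappa$. It is *$s$-soft* if $\phi(k)$ vanishes for $\theta(k)>s^2$. For an $s$-soft vertex with $|\phi|\le1$, the Cauchy–Schwarz inequality and (4.6) give
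$$
\Big\|\int\phi(k)a(k)\psi\,\mathrm dk\Big\|\le Cs^{1/2}\,\big\|\mathrm d\Gamma\big(\theta1(\theta\le s^2)\big)^{1/2}\psi\big\|. \tag{4.7}
$$
Every vertex is $s$-soft for some $s\le C$.

We say that $X$ has *order $j$* if $(1+Z)^{l-j}X(1+Z)^{-l}$ is bounded for $|l|\le4$, uniformly in $P$ and $e$. By (4.7), a vertex with $|\phi|\le(1+Z)^j$ has order $j+1$.

### 4.3 Elimination of the virtual states

Write $H=H_0+V$, where $V=g(a(v)+a^*(v))-\sigma(\nu(p))$.

Choose a small $\delta>0$, depending only on $\mu$ and $\eta$, with $\delta<\epsilon_0$ and the following property. Every configuration obtained from $\{Z\le\delta\}$ by adding $j\ge1$ bosons with $|k|\le\kappa$ satisfies $|D|>2\delta\sqrt{1+T}$. This is possible because such a configuration has $D\ge j\epsilon_0-\delta$ and $T\le\delta^2+Cj$.

Let $\chi$ and $\bar\chi$ be smooth functions of $D/(\delta\sqrt{1+T})$ with $\chi^2+\bar\chi^2=1$. We take $\chi=1$ where the argument is in $[-1,1]$, and $\chi=0$ where it is outside $[-2,2]$. For $|\lambda|\le1$ put
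$$
r_\lambda=\frac{\bar\chi^2}{D-\mathrm i\lambda},\qquad\mathcal V_\lambda=V\sum_{l\ge0}(-r_\lambda V)^l .
$$

The operators $V$, $r_\lambda$ and $\chi$ have orders $1$, $-1$ and $0$. By (4.5) and $|\nabla_pv|+|\nabla_p\sigma|\le C/\Theta$, one derivative raises each of these orders by one. The bounds for $V$ and $\dot V$ carry a factor $|g|$.

So, for $|g|\le g_0$ with $g_0$ independent of $P$ and $e$, the series converges. Moreover
$$
\mathsf V:=\chi\mathcal V_0\chi\ \text{ has order }1,\qquad\dot{\mathsf V}\ \text{ has order }2,\qquad\text{with bounds }C|g|. \tag{4.8}
$$

The smooth Feshbach formula [GH08, Theorem 1] now gives, for $\lambda>0$,
$$
(H-e-\mathrm i\lambda)^{-1}=r_\lambda-r_\lambda\mathcal V_\lambda r_\lambda+(1-r_\lambda\mathcal V_\lambda)\chi\,\big(D-\mathrm i\lambda+\chi\mathcal V_\lambda\chi\big)^{-1}\chi(1-\mathcal V_\lambda r_\lambda). \tag{4.9}
$$
Let $\mathsf H=D+\mathsf V$. The operator to be inverted is $\mathsf H-\mathrm i\lambda(1+\mathsf R)$, where
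$$
\mathsf R=\chi\mathcal V_\lambda\frac{\bar\chi^2}{D(D-\mathrm i\lambda)}\mathcal V_0\chi,\qquad\|\mathsf R\|\le Cg^2\le\tfrac12 .
$$

On the support of $\chi$ we have $H_0\le C'$. A term of the series that starts or ends with $\chi$ and contains $l$ factors $V$ therefore only involves configurations with $H_0\le C'+Cl$. On these, differentiated factors are bounded by $C'$ times a power of $l$. Hence $\mathsf V$, $\mathsf R$ and $\chi(1-\mathcal V_\lambda r_\lambda)$ are bounded by $C'$, uniformly in $\lambda$, and so are their first two derivatives.

The next lemma is the central estimate. It shows that the effective interaction is dominated by $Z$ even where $Z$ is small, that is, at the thresholds.

**Lemma 4.2.** *For small $g$,*
$$
\|\mathsf V\psi\|\le C|g|\,\|Z\psi\|,\qquad|\langle\psi,\dot{\mathsf V}\psi\rangle|\le C|g|\,\|Z\psi\|^2,
$$
*and*
$$
\|\dot{\mathsf V}\psi\|\le C'\|Z\psi\|,\qquad|\langle\psi,\ddot{\mathsf V}\psi'\rangle|\le C'\|Z\psi\|\,\|Z\psi'\| .
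$$

*Proof.* Let $X$ be one of $\mathsf V$, $\dot{\mathsf V}$, $\ddot{\mathsf V}$. It is a sum of words $\chi Vr_0\cdots r_0V\chi$ in which at most two factors are differentiated. For $X=\ddot{\mathsf V}$, read $C'$ in place of $C$ below.

*Step 1: the diagonal part.* Regard the bosons present initially as a second, uncoupled species. That is, on $\mathcal F\otimes\mathcal F$ let the vertices act on the first factor, while $A$ and all multiplication operators involve the bosons of both factors. The compression of the resulting operator to $\varnothing\otimes\mathcal F$ is a multiplication operator, which we call $X^{\rm d}$.

On $\{Z<\delta\}$ we have $\chi=1$ and $r_0=0$. As soon as bosons are added, $\chi=0$ by the choice of $\delta$. So on this set $\mathsf V^{\rm d}=m(p,D)$, where, on the fibre of total momentum $p$,
$$
m(p,D)=\Big\langle\varnothing,V\sum_{l\ge0}(-rV)^l\varnothing\Big\rangle,\qquad r=\frac{1(N\ge1)}{H_0(p)-S(p)+D}.
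$$
The function $D+m(p,D)$ is the Schur complement of $H(p)-S(p)+D$ with respect to the vacuum. Since $S(p)$ is an eigenvalue, $m(p,0)=0$.

Thus $m=D\,m_1(p,D)$ with a smooth function $m_1$. Termwise differentiation, as in Lemma 4.1, gives
$$
|m_1|+|\partial_Dm_1|+\Theta(p)|\nabla_pm_1|\le Cg^2 .
$$
Because $A\varnothing=0$, the diagonal parts of $\dot{\mathsf V}$ and $\ddot{\mathsf V}$ are $\dot m$ and $\ddot m$. By (4.4) and (4.5), on $\{Z<\delta\}$,
$$
|m|\le Cg^2Z,\qquad|\dot m|\le Cg^2Z^2,\qquad|\ddot m|\le C'Z^2. \tag{4.10}
$$

*Step 2: soft vertices.* We claim that, for $s\le s'\le\delta/2$,
$$
\|(X-X^{\rm d})1(Z\le s)\|\le C|g|s^{3/2}, \tag{4.11}
$$
$$
\|1(Z\le s')(X-X^{\rm d})1(Z\le s)\|\le C|g|(ss')^{3/2}. \tag{4.12}
$$

Consider a word with $l$ factors $V$, applied to a vector supported in $\{Z\le s\}$. All intermediate configurations satisfy
$$
Z\le Cl,\qquad\mathrm d\Gamma(\theta1(\theta\le s^2))\le(l+1)s^2,
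$$
and the second inequality also holds with $s'$ in place of $s$. By (4.7) and its adjoint, an $s$-soft vertex in the word is bounded by $|g|s^{3/2}$ times a polynomial in $l$. An $s'$-soft vertex is bounded in the same way by $|g|s'^{3/2}$. Polynomials in $l$ do not affect the geometric convergence of the series.

Let $X_s$ and $X_s^{\rm d}$ be obtained by restricting all vertices to $\theta>s^2$. On $\{Z\le s\}$ every boson has $\theta\le s^2$, so $X_s$ does not touch the bosons present initially. The final factor $\chi$, differentiated or not, vanishes if any added boson remains. Therefore
$$
X_s1(Z\le s)=X^{\rm d}_s1(Z\le s).
$$
Expand $X-X_s$ and $X^{\rm d}-X^{\rm d}_s$ according to the position of the first $s$-soft vertex. This proves (4.11).

For (4.12), each word that contributes must contain a further $s'$-soft vertex. In $X^{\rm d}$ this is clear, since every created boson is annihilated again. In $X$, the initial and final configurations contain only bosons with $\theta\le s'^2$. If there were just one $s'$-soft vertex, the two configurations would differ by exactly one boson with $|k|\le\kappa$. Their values of $D$ would then differ by at least $\epsilon_0>2s'$, which is impossible. Expanding also according to the position of the second vertex proves (4.12).

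*Step 3: summation.* Decompose $\psi$ into a part supported in $\{Z>\delta/2\}$ and dyadic parts $\psi_s$ supported in $\{s/2<Z\le s\}$. Then
$$
\sum_ss^{3/2}\|\psi_s\|\le C\|Z\psi\| .
$$
For the diagonal contribution of the dyadic parts use (4.10). Between two dyadic parts use (4.12) and the symmetry of $X$. Between a dyadic part and an arbitrary vector use (4.11). On $\{Z>\delta/2\}$ we have $1+Z\le CZ$, and we use (4.8) or the boundedness of $\dot{\mathsf V}$ and $\ddot{\mathsf V}$. The four inequalities follow. ∎

### 4.4 The resolvent bound

Put $M=\dot{\mathsf H}=\dot D+\dot{\mathsf V}$. By (4.5) and Lemma 4.2,
$$
\langle\psi,M\psi\rangle\ge\big(\tfrac12-C|g|\big)\|Z\psi\|^2-C\|D\psi\|^2,\qquad\|D\psi\|\le\|\mathsf H\psi\|+C|g|\,\|Z\psi\| .
$$
We now fix $g_0$ such that, for $|g|<g_0$,
$$
\langle\psi,M\psi\rangle\ge\tfrac14\|Z\psi\|^2-C\|\mathsf H\psi\|^2. \tag{4.13}
$$
This is the last restriction on $g$, and it does not depend on $P$ or $e$. We also have
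$$
\|M\psi\|\le C'\|Z\psi\|,\qquad|\langle\psi,\dot M\psi'\rangle|\le C'\|Z\psi\|\,\|Z\psi'\|. \tag{4.14}
$$

**Lemma 4.3.** *If $\xi\in D(A)$ and $\|\xi\|+\|Z^{-1}\xi\|+\|Z^{-1}A\xi\|\le1$, then for $0<\lambda\le1$*
$$
\big|\langle\xi,(\mathsf H-\mathrm i\lambda(1+\mathsf R))^{-1}\xi\rangle\big|\le C' .
$$

*Proof.* For $0\leq\varepsilon\le\varepsilon'$, with $\varepsilon'$ small depending on $P$ and $e$, let
$$
\mathsf K=\mathsf H-\mathrm i\lambda(1+\mathsf R)-\mathrm i\varepsilon M .
$$
This operator is closed on $D(H_0)$, and its adjoint has the same domain. Taking imaginary parts and using (4.14),
$$
\tfrac\lambda2\|\psi\|^2+\varepsilon\langle\psi,M\psi\rangle\le|\langle\psi,\mathsf K\psi\rangle|,\qquad\|\mathsf H\psi\|\le\|\mathsf K\psi\|+2\lambda\|\psi\|+C'\varepsilon\|Z\psi\| .
$$
With (4.13) and $\varepsilon'$ small, this gives
$$
\lambda\|\psi\|^2+\varepsilon\|Z\psi\|^2\le C'\big(|\langle\psi,\mathsf K\psi\rangle|+\varepsilon\|\mathsf K\psi\|^2\big).
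$$
The same holds for $\mathsf K^*$, so $\mathsf K$ is invertible.

Let $\mathsf G=\mathsf K^{-1}$ and $\Phi(\varepsilon)=\langle\xi,\mathsf G\xi\rangle$. For $\psi=\mathsf G\xi$ and for $\psi=\mathsf G^*\xi$ we obtain
$$
\lambda\|\psi\|^2+\varepsilon\|Z\psi\|^2\le C'(1+|\Phi|). \tag{4.15}
$$
Since $|\Phi|\le\|Z\mathsf G\xi\|$, it follows that $|\Phi(\varepsilon')|\le C'$.

The group $\mathrm e^{\mathrm itA}$ is strongly continuous on $D(H_0)$. Along it, $\mathsf K$ is strongly differentiable as a map from $D(H_0)$ to its dual. Hence $\dot{\mathsf G}=-\mathsf G\dot{\mathsf K}\mathsf G$ as forms on $D(A)$. As $M=\dot{\mathsf K}+\mathrm i\lambda\dot{\mathsf R}+\mathrm i\varepsilon\dot M$,
$$
\frac{\mathrm d\mathsf G}{\mathrm d\varepsilon}=\mathrm i\mathsf GM\mathsf G=-\mathrm i\dot{\mathsf G}-\lambda\mathsf G\dot{\mathsf R}\mathsf G-\varepsilon\mathsf G\dot M\mathsf G .
$$
We have $|\langle\xi,\dot{\mathsf G}\xi\rangle|\le\|Z\mathsf G\xi\|+\|Z\mathsf G^*\xi\|$. So (4.14) and (4.15) give
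$$
|\Phi'(\varepsilon)|\le C'\varepsilon^{-1/2}(1+|\Phi(\varepsilon)|).
$$
Gronwall's inequality bounds $\Phi(0)$, uniformly in $\lambda$. ∎

*Proof of Theorem 2.2.* Let $\varphi\in\mathcal D$. The first two terms in (4.9) are uniformly bounded. By Lemma 4.3 and polarisation, Condition 2.4 b) follows if
$$
\xi=\chi(1-\mathcal V_\lambda r_\lambda)\varphi
$$
satisfies $\|Z^{-1}\xi\|+\|Z^{-1}A\xi\|\le C'$, uniformly for $|\lambda|\le1$.

Both $\xi$ and $A\xi$ are sums of words, with at most one factor differentiated, applied to $\varphi$ or to $A\varphi\in\mathcal D$. Let $s<\min(\delta/2,\,e-S(P))$ and multiply from the left by $1(Z\le s)$. Words that contain an $s$-soft vertex contribute at most $C's^{3/2}$. This follows from Step 2 of the proof of Lemma 4.2, applied to their adjoints.

The remaining words conserve the number $N_s$ of bosons with $\theta\le s^2$. The vacuum has $Z\ge e-S(P)$, so $N_s\ge1$ on $\{Z\le s\}$. These words therefore contribute at most
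$$
C'\big(\|N_s^{1/2}\varphi\|+\|N_s^{1/2}A\varphi\|\big)\le C's^{3/2}.
$$
Here we used that $\{\theta\le s^2\}$ has measure $O(s^3)$ within any fixed ball. Summing over dyadic $s$ gives the required bound.

Together with Lemma 4.1, this verifies Condition 2.4 for every $E$ and all $|g|<g_0$. Theorem 2.2 now follows from Proposition 2.5. ∎

## 5 Remaining Problems

We have not proved completeness at all energies and without cutoff simultaneously. The constant $g_0$ depends on $\eta$, and $g_E$ depends on $E$. For Eckmann's renormalised model one would need a version of Lemma 4.2 that remains uniform when a very fast nucleon is accompanied by equally fast bosons. The cutoff decouples such bosons in our proof. By Proposition 2.5, what remains to be checked there is Condition 2.4.

At large coupling our result is conditional. Condition 2.4 b) excludes excited mass shells, and we do not treat scattering into such shells.

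## A Appendix

*Proof of Lemma 3.1.* Under Condition 2.1, the form factor and all its derivatives in $p$ and $k$ are bounded by a constant times $\omega(k)^{-1}$. For $v_{\rm E}$ this follows from $\omega(k)\le C\Theta(p)\Theta(p-k)$.

We treat case b), starting with finite $\Lambda$; there the sharp cutoff is not differentiated. Case a) is the same with $E_\Lambda=0$, the diagonal term below being bounded.

Let $\lambda\ge E+1$, $Q=L(P)-e+\lambda$ and $r=Q^{-1}$. Write $\mathcal F_s$ for the scale of spaces with norms $\|Q^s\psi\|$. We have $Q\ge1+H_f$ and $Q_k\ge\max(Q,\omega(k))$. With $\alpha=g\,a(v)$ and $t=E_\Lambda(p)-\alpha r\alpha^*$, the Hamiltonian $H_\Lambda$, including its counter term, satisfies
$$
H_\Lambda-e+\lambda=(1+\alpha r)\,Q\,(1+r\alpha^*)+t. \tag{A.1}
$$

By the Cauchy–Schwarz inequality,
$$
\|\alpha\psi\|\le C|g|\,\|\omega^{-13/8}\|_{L^2}\,\|\mathrm d\Gamma(\omega^{5/4})^{1/2}\psi\|\le C|g|\,\|Q^{5/8}\psi\| .
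$$
The operator $t$ has a diagonal part and an exchange part. The diagonal part is
$$
g^2\int v(p,k)^2\Big(\frac1{\Theta(p-k)+\omega(k)}-\frac1{Q_k}\Big)\mathrm dk .
$$
The bracket is at most $Q^{1/4}\omega(k)^{-5/4}$, so this part is bounded by $Cg^2Q^{1/4}$.

In the exchange part the resolvent contains both bosons $k$ and $k'$. It is bounded by $(\omega(k)\omega(k'))^{-1/8}(Q_kQ_{k'})^{-3/8}$. Moreover
$$
\int\omega(k)^{-9/8}\,\|a(k)Q^{-3/8}\psi\|\,\mathrm dk\le C\|Q^{1/8}\psi\| .
$$
Hence $t:\mathcal F_{1/8}\to\mathcal F_{-1/8}$ has norm at most $Cg^2$. Altogether,
$$
r\alpha:\mathcal F_{5/8}\to\mathcal F_1,\qquad rt:\mathcal F_{1/8}\to\mathcal F_{7/8},\qquad r\alpha^*:\mathcal F_0\to\mathcal F_{3/8}. \tag{A.2}
$$
These bounds are uniform in $\Lambda$ and $q$. They also hold for all $q$-derivatives, since the derivatives of $\Theta$ are bounded. The operators converge in these norms as $\Lambda\to\infty$, because the integrals above converge.

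Expanding the inverse of (A.1) gives
$$
R=\sum_{l\ge0}(-1)^l\sum rX_1rX_2\cdots X_lr .
$$
The inner sum runs over $X_j\in\{\alpha,\alpha^*,t\}$ such that no $\alpha$ stands immediately to the left of an $\alpha^*$. With this restriction the maps (A.2) can be composed, with a power $Q^{-1/4}$ to spare at each junction. A term of length $l\ge1$ thus maps $\mathcal F_{-3/8}$ to $\mathcal F_{3/8}$ with norm at most
$$
\big(C(|g|+g^2)\big)^l(\lambda-E)^{-(l-1)/4}.
$$

For all large $\lambda$, the series and its $q$-derivatives therefore converge, and we may let $\Lambda\to\infty$ termwise. Since the resolvent exists for all large $\lambda$, it is positive. As $Q\ge\Theta(P)-e+\lambda$, we get
$$
\|\partial_q^\gamma R\|\le C_\gamma(\Theta(P)-e+\lambda)^{-3/4}. \tag{A.3}
$$
The statements on the dependence on $g$ follow from the same series.

A term of length $l$ changes $N$ by at most $l$, and $N+1\le Q$. So $(N+1)^{m+3/8}R(N+1)^{-m}$ is bounded for every $m\ge0$. It follows that $N^{3j/8}R^j$ is bounded.

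Finally, the pull-through formula gives
$$
\delta_kR=-g\,R_k\,v(p,k)\,R .
$$
It holds for finite $\Lambda$, and in the limit because $a$ is closed. By (A.3), the operator $R_k$ and its $k$-derivatives are $O(\omega(k)^{-3/4})$. Hence $\|\partial_k^\gamma\delta_kR\|\le C_\gamma\omega(k)^{-7/4}$, and $R\in\mathcal M$. ∎
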